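\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{hyp}[theorem]{Hypothesis}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Approximate Pure Nash Equilibria in Weighted Congestion Games:\\ Better Guarantees and the Limits of Efficient Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how well pure Nash equilibria can be approximated in polynomial time in weighted congestion games with polynomial latencies of constant degree $d$. The best known factors are $\frac{3+\sqrt5}{2}+\epsilon$ for $d=1$ and $(d/\ln 2)^d\,\mathrm{poly}(d)$ in general. No hardness of approximation was known.

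We give a deterministic polynomial-time algorithm with guarantee $2+\epsilon$ for $d=1$ and $((1+o(1))\,d/\ln d)^d$ in general. We then show that an exponential dependence on $d$ is necessary. Unless all of {\sf PLS} is solvable in quasi-polynomial time, the factor $\lfloor 2^{d/20}\rfloor$ is out of reach for large $d$, and linear games have no PTAS, even with unit weights. Finally, assuming a local form of the hardness of unique games, we reduce Sink-of-Verifiable-Line in quasi-polynomial time to achieving the factor $((1-o(1))\,d/(2e\ln d))^d$. Under that assumption and the hardness of this problem, the best achievable factor is $\Theta(d/\log d)^d$.
\end{abstract}

\section{Introduction}
A pure Nash equilibrium is a credible prediction of selfish behavior only if it exists and can be found. In weighted congestion games both requirements can fail. It is therefore natural to settle for a $\rho$-approximate equilibrium, in which nobody can reduce her cost by a factor of more than $\rho$. This paper is about the smallest $\rho$ for which such a state can be computed efficiently.

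\head{Problem statement and related work.}
In a weighted congestion game, each player selects a set of resources, and the latency of a resource depends on the total weight of its users. We consider latencies that are polynomials of degree at most $d$ with non-negative coefficients. Equilibria exist for unit weights \cite{R73} and for $d=1$ \cite{FKS05}, but finding one is {\sf PLS}-complete \cite{FPT04}. In general, $d$-approximate equilibria exist \cite{CF19}, while $\tilde\Theta(\sqrt d)$-approximate ones need not \cite{CGGPW}.

Caragiannis, Fanelli, Gravin, and Skopalik \cite{CFGS} gave the first efficient algorithm for weighted games. Its guarantee is $\frac{3+\sqrt5}{2}+\epsilon$ for $d=1$ and $d^{2d+o(d)}$ in general. Feldotto et al.~\cite{FGKS} obtained $(d/\ln2)^d\,\mathrm{poly}(d)$ with a randomized algorithm, and Giannakopoulos, Noarov, and Schulz \cite{GNS} obtained $d^{d+o(d)}$ deterministically. For unit weights, Skopalik and Vijayalakshmi \cite{SV20} improved the factors for small $d$ (to $1.61+\epsilon$ for $d=1$) by letting some players respond to modified costs.

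Skopalik and V\"ocking \cite{SV08} proved {\sf PLS}-hardness for every $\rho$ when the latencies are arbitrary. For polynomials with non-negative coefficients, no inapproximability result was known. Giannakopoulos \cite{G23} lists this gap among the main open problems of the area.

\head{Our contribution.}
Our algorithm (Theorem~\ref{thm:main}) has guarantee $2+\epsilon$ for linear weighted games and $((1+o(1))d/\ln d)^d$ for degree $d$. The latter improves on \cite{FGKS,GNS} by a factor of $\Theta(\log d)^d$. We keep the phases and partial potentials of \cite{CFGS} and, as in \cite{SV20}, use modified costs. The new ingredient is a tax proportional to what a player would pay if she were alone. It removes the worst equilibria of weighted games, and it cancels out in the analysis of a phase.

We also prove what appear to be the first lower bounds. Theorem~\ref{thm:pls} rules out a PTAS for every $d$, and a factor $2^{o(d)}$, unless {\sf PLS} has quasi-polynomial algorithms. Theorem~\ref{thm:ug} matches our algorithm up to a constant in the base of the exponent, but it depends on Hypothesis~\ref{hyp}. The obstacle in both proofs is that players with small costs have almost no influence on players with large costs. We overcome it with gadgets that pass a probabilistically checkable proof to ever higher cost scales.

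\head{Roadmap.}
Section~\ref{sec:prelim} has the definitions. Section~\ref{sec:tax} introduces taxed games, and Section~\ref{sec:algo} presents the algorithm. The lower bounds are in Section~\ref{sec:hard} and open problems in Section~\ref{sec:open}. The appendices contain all proofs omitted from the main text.

\section{Definitions and preliminaries}\label{sec:prelim}
A \emph{weighted congestion game} has a set $\N$ of $n$ players and a set of resources. Player $u$ has a weight $w_u>0$ and a set of strategies, each of which is a set of resources. Resource $e$ has latency $f_e(x)=\sum_{k=0}^d a_{e,k}x^k$ with $a_{e,k}\ge0$. In a \emph{state} $S=(s_u)_{u\in\N}$, let $x^A_e(S)$ be the total weight of the players of $A\subseteq\N$ who use $e$. The cost of $u$ is $c_u(S)=w_u\sum_{e\in s_u}f_e(x^\N_e(S))$. A deviation to $s$ is a \emph{$\rho$-move} if $c_u(S_{-u},s)<c_u(S)/\rho$. A state without $\rho$-moves is a \emph{$\rho$-approximate equilibrium}. We use the same terms for other cost functions.

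The degree $d$ is a constant. As usual, we assume that a cheapest strategy under given non-negative resource prices can be found in polynomial time. This holds for explicit strategy lists and for paths in a network.

Our reductions start from two problems on a circuit $C:\{0,1\}^n\to\{0,1\}^n$; we identify strings with integers. In {\sc Iter}, which is {\sf PLS}-complete (see \cite{FGHS}), we have $C(0)>0$ and seek $w$ with $C(w)>w$ and $C(C(w))\le C(w)$. In \emph{Sink-of-Verifiable-Line} ({\sc SVL}) we are also given $w_0$, an integer $t^*<2^n$, and a circuit $\mathrm{Ver}$. We are promised that, for $t\le t^*$, $\mathrm{Ver}(w,t)=1$ exactly when $w=C^t(w_0)$. The task is to find $C^{t^*}(w_0)$. This is hard under subexponential cryptographic assumptions \cite{BPR}.

\section{Taxed games}\label{sec:tax}
For $A\subseteq\N$, define
\[\Phi^A(S)=\sum_e\sum_{k=0}^d\frac{a_{e,k}}{k+1}\Big(x_e^A(S)^{k+1}+k\sum_{u\in A:\,e\in s_u}w_u^{k+1}\Big).\]
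For $d=1$ this is the potential of \cite{FKS05}; similar approximate potentials appear in \cite{CF19,GNS}. For $R\subseteq A$, the \emph{partial potential} is $\Phi^A_R=\Phi^A-\Phi^{A\setminus R}$. We omit the superscript when $A=\N$. The \emph{marginal cost} of $u$ is $\hat c_u=\Phi_{\{u\}}$.

Given $\lambda>0$, the \emph{tax} on strategy $s$ is $t_u(s)=\lambda w_u\sum_{e\in s}f_e(w_u)$, and the \emph{taxed cost} is $\tilde c_u(S)=\hat c_u(S)+t_u(s_u)$. By construction, $\tilde\Phi=\Phi+\sum_u t_u(s_u)$ is an exact potential for the taxed costs.

\head{Properties of partial potentials.}
\begin{claim}\label{cl:basic}
We have $c_u/(d+1)\le\hat c_u\le c_u$, and $\hat c_u=c_u$ if $d=1$. Moreover, $\Phi_R^A$ is non-decreasing in $A$. Consequently, $\sum_{u\in R}t_u(s_u)\le\lambda\Phi_R(S)$ for every $R$, and in particular $t_u(s_u)\le\lambda\hat c_u(S)$.
\end{claim}

The next statement is the analogue of a lemma of \cite{CFGS}.

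\begin{lemma}\label{lem:effect}
Let $u\notin R$, $\epsilon\in(0,1]$, and $\xi=(1+2(d+1)/\epsilon)^{d+1}$. Then
$\hat c_u(S)\le(1+\epsilon)\Phi_{\{u\}}^{\N\setminus R}(S)+\xi\,\Phi_R^{\N\setminus\{u\}}(S)$.
\end{lemma}

\head{The stretch under taxes.}
The following lemma compares the \emph{untaxed} potential of a \emph{taxed} equilibrium with that of any other state. It is a smoothness inequality in the sense of \cite{R15,SV20}.

\begin{lemma}\label{lem:stretch}
Let $q\in[1,2]$. There are $\lambda,\mu,\beta>0$ with $\beta\ge\max\{2,\mu,1+\lambda\}$ such that, whenever $S$ and $S'$ agree outside $R$,
\[\Phi_R(S)\le\beta\,\Phi_R(S')+\mu\sum_{u\in R}\big(\tilde c_u(S)-q\,\tilde c_u(S_{-u},s'_u)\big).\]
For $d=1$ we can take $\beta=2q^2$. For $d\ge2$ the constants depend only on $d$, and $\beta=((1+o(1))d/\ln d)^d$.
\end{lemma}

\section{The algorithm}\label{sec:algo}
The input is a game, a state, and $\gamma\in(0,1/10]$. Let $q=1+\gamma$, take $\lambda,\mu,\beta$ from Lemma~\ref{lem:stretch}, and let $p=q\beta$. Let $b_1=1+W\sum_ef_e(W)$, where $W$ is the total weight; this exceeds every cost. Let $c_{\min}$ be the least positive number of the form $w_uf_e(w_u)$. Put
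\[m=1+\lceil\log_2(b_1/c_{\min})\rceil,\quad \epsilon=\frac{\gamma}{2m},\quad Z=\frac{2p(1+\lambda)n}{\gamma},\quad g=\frac{2\xi Zp}{\gamma},\quad b_i=b_1g^{1-i},\]
with $\xi$ as in Lemma~\ref{lem:effect}.

\begin{center}\fbox{\begin{minipage}{0.93\textwidth}
{\bf Algorithm 1.} Initially no player is frozen. For phase $i=1,\dots,m$:
\begin{enumerate}
\item As long as possible, let a non-frozen player $u$ make one of the following moves:\\
a \emph{large move}, that is, a $p$-move for $\hat c_u$, if $\hat c_u(S)\ge b_i$;\\
a \emph{small move}, that is, a $q$-move for $\tilde c_u$, if $b_{i+1}\le\hat c_u(S)<b_i$.
\item Freeze all players with $\hat c_u(S)\ge b_i$.
\end{enumerate}
\end{minipage}}\end{center}

\begin{theorem}\label{thm:main}
Algorithm 1 runs in time polynomial in the input size and $1/\gamma$. It computes a $\rho_d$-approximate equilibrium, where $\rho_1=2+O(\gamma)$ and $\rho_d=((1+o(1))d/\ln d)^d$.
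\end{theorem}

Since $p\ge q(1+\lambda)$ and $\hat c_u\le\tilde c_u\le(1+\lambda)\hat c_u$, a large move is also a $q$-move for $\tilde c_u$. So every move decreases $\tilde\Phi$, and every phase ends. Let $S^0$ be the initial state, $S^i$ the state after phase $i$, and $R_i$ the set of players who move in phase $i$. The analysis rests on the fact that these players carry little potential.

\begin{lemma}\label{lem:key}
For every $i\ge1$, both $\Phi_{R_i}(S^{i-1})$ and $\Phi_{R_i}(S^i)$ are at most $Zb_i$.
\end{lemma}

\begin{lemma}
The number of moves is polynomial in the input size and $1/\gamma$.
\end{lemma}
\begin{proof}
By Claim~\ref{cl:basic} and Lemma~\ref{lem:key}, phase $i$ decreases $\tilde\Phi$ by at most $(1+\lambda)\Phi_{R_i}(S^{i-1})\le(1+\lambda)Zb_i$. Each move decreases it by at least $(1-1/q)b_{i+1}$. So each of the $m$ phases has at most $(1+\lambda)Zgq/\gamma$ moves, and $m$, $Z$, $g$ are polynomial.
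\end{proof}

\begin{lemma}
The final state is a $(1+O(\gamma))\beta$-approximate equilibrium for the marginal costs.
\end{lemma}
\begin{proof}
A player who is never frozen has marginal cost below $b_m\le c_{\min}$, hence zero. Suppose $u$ is frozen in phase $j$. Fix any strategy $s$ of $u$, possibly her own, and let $y_i=\hat c_u(S^i_{-u},s)$. She has no $p$-move in $S^j$, so $y_j\ge b_j/p$.

For $i>j$, the states $S^{i-1}$ and $S^i$ agree outside $R_i$, and $u\notin R_i$. Lemmas~\ref{lem:effect} and~\ref{lem:key} and the monotonicity in Claim~\ref{cl:basic} give
\[y_i\le(1+\epsilon)y_{i-1}+\xi Zb_i\quad\text{and}\quad y_{i-1}\le(1+\epsilon)y_i+\xi Zb_i .\]
We have $(1+\epsilon)^m\le q$ and $\sum_{i>j}\xi Zb_i\le2\xi Zb_j/g=\gamma b_j/p\le\gamma y_j$. Hence $(1/q-\gamma)y_j\le y_m\le q^2y_j$. Apply this to her own strategy and to any alternative. It shows that she cannot improve in $S^m$ by a factor of more than $pq^2/(1/q-\gamma)$.
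\end{proof}

By Claim~\ref{cl:basic}, returning to the true costs loses nothing for $d=1$ and a factor of $d+1$ otherwise. This proves Theorem~\ref{thm:main}.

\section{Hardness of approximation}\label{sec:hard}
\begin{theorem}\label{thm:pls}
There is an absolute constant $\epsilon_0>0$ such that the following holds for $\rho=1+\epsilon_0$ and every $d\ge1$, and also for $\rho=\lfloor2^{d/20}\rfloor$ and every sufficiently large $d$. {\sc Iter} reduces in quasi-polynomial time to computing a $\rho$-approximate equilibrium in a congestion game of degree $d$ with unit weights.
\end{theorem}

For the matching bound we use unique games \cite{K02}. A unique game is a bipartite graph with sides $U$ and $W$ and a permutation $\pi_e$ of $[R]$ on each edge $e=(u,v)$. A labeling $\Lambda$ satisfies $e$ if $\pi_e(\Lambda(v))=\Lambda(u)$.

\begin{hyp}[Local hardness of unique games]\label{hyp}
For all $\delta,\eta>0$ there are a constant $R$ and an algorithm that does the following in time $\mathrm{poly}(s)$. Given a 3CNF formula of size at most $s$, it outputs a unique game over $[R]$ on a regular graph of constant degree, whose size depends only on $s$. For each vertex $v$, it also outputs a function $\Lambda_v$, with values in $[R]$, of constantly many variables of the formula.
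\begin{itemize}
\item Evaluating the $\Lambda_v$ on a satisfying assignment satisfies at least a $1-\eta$ fraction of the edges.
\item If every assignment violates a $\delta$ fraction of the clauses, no labeling satisfies more than an $\eta$ fraction.
\end{itemize}
\end{hyp}

This is the Unique Games Conjecture with the extra requirement that the intended labels be local functions of the assignment. A proof of the conjecture has recently appeared as a preprint \cite{OAI}. In its outline, the intended label is computed from constantly many parity equations, which suggests that the reduction is local. That paper's theorem does not assert locality and we have not verified it, so we keep it as a hypothesis.

\begin{theorem}\label{thm:ug}
Assume Hypothesis~\ref{hyp}. There is $\rho=((1-o(1))\,d/(2e\ln d))^d$ such that, for every sufficiently large $d$, {\sc SVL} reduces in quasi-polynomial time to computing a $\rho$-approximate equilibrium in a weighted congestion game of degree $d$.
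\end{theorem}

\head{Wires and circuits.}
From now on all latencies have the form $ax^d$, and we call $a$ the \emph{coefficient}. Fix an integer $L$ with $\rho^2<(1+(L+1)^d)/2$. A \emph{wire} is a group of $L^2$ players of weight $1/L$, each with strategies $0$ and $1$. It \emph{carries} $b$ if all its members play $b$. A \emph{signal} is a bit carried by a wire, or the indicator that a given unit-weight player plays a given strategy. Circuits are simulated with geometrically decreasing costs, a standard device (see, e.g., \cite{SV08,CGGPW}).

\begin{lemma}\label{lem:wires}
Given $\sigma>0$ and a circuit with $s$ gates whose inputs are signals, we can add one wire per gate so that the following holds. If all other resources add latency at most $\sigma$ to each member of these wires, then in every $\rho$-approximate equilibrium each wire carries the value of its gate. The players who supply the inputs incur additional latency at most $\sigma2^{\mathrm{poly}(s)}$.
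\end{lemma}

\head{Lifts.}
A circuit only passes information to smaller cost scales. A lift passes it in the other direction. A \emph{statement} is a circuit $\chi$ of size at most $N$, and its \emph{witnesses} are the inputs that it accepts.

\begin{dfn}
A \emph{$\rho$-lift} consists of a bound $Q=2^{\mathrm{polylog}\,N}$, circuits $\mathrm{Ctl},\mathrm{Enc},\mathrm{Dec}$ of size at most $Q$, and, for each \emph{height} $H$, a gadget of unit-weight players, all constructible in time $\mathrm{poly}(Q,H)$. The gadget shares resources with \emph{control wires} and \emph{input wires}, and some of its players are \emph{output players}. We require the following.
\begin{enumerate}
\item The gadget adds latency at most $Q$ to each member of an input wire, and at most $Q2^H$ to each member of a control wire.
\item Suppose that outside resources add latency at most $2^H$ to each output player and none to the other players of the gadget. Consider a $\rho$-approximate equilibrium in which the control wires carry $\mathrm{Ctl}(\chi)$ and the input wires carry $\mathrm{Enc}(\chi,w)$ for a witness $w$. Then $\mathrm{Dec}$, applied to the signals of the output players, returns a witness of $\chi$.
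\end{enumerate}
A \emph{weak} lift needs to satisfy (2) only for statements with exactly one witness.
\end{dfn}

\begin{lemma}\label{lem:outer}
A $\rho$-lift yields a quasi-polynomial reduction from {\sc Iter} to computing a $\rho$-approximate equilibrium. A weak $\rho$-lift yields one from {\sc SVL}.
\end{lemma}
\begin{proof}
We use $n$ lifts and circuits $\Gamma_0,\dots,\Gamma_n$. The circuits compute bits $\alpha_1,\dots,\alpha_n$, and the first $i-1$ bits determine a statement $\chi_i$.
\begin{itemize}
\item For {\sc Iter}, $\chi_i(w)$ says that $C(w)>w$ and that $w$ begins with $\alpha_1\cdots\alpha_{i-1}1$.
\item For {\sc SVL}, it says that $t=\alpha_1\cdots\alpha_{i-1}10\cdots0$ satisfies $t\le t^*$ and $\mathrm{Ver}(w,t)=1$.
\end{itemize}
Circuit $\Gamma_{i-1}$ supplies $\mathrm{Ctl}(\chi_i)$ to lift $i$. Circuit $\Gamma_i$ decodes a string $w_i$ from lift $i$ and sets $\alpha_i=\chi_i(w_i)$. Let $w^*=w_i$ for the last $i$ with $\alpha_i=1$. If there is no such $i$, let $w^*$ be the starting point ($0$ or $w_0$). Circuit $\Gamma_n$ computes $w^*$ and supplies $\mathrm{Enc}(\chi_i,C(w^*))$ to lift $i$, for every $i$.

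Choose the scales from the bottom up. Use $\sigma=Q$ for $\Gamma_n$. For $i=n,\dots,1$, choose the height of lift $i$ so that its output players tolerate $\Gamma_i$. Then choose $\sigma$ for $\Gamma_{i-1}$ so that it tolerates lift $i$ and all later circuits. All heights are $\mathrm{poly}(Q,n)$, so the game has quasi-polynomial size.

In a $\rho$-approximate equilibrium, all circuits are correct by Lemma~\ref{lem:wires}. Write $\alpha=\alpha_1\cdots\alpha_n$. For {\sc Iter}, we have $C(w^*)>w^*\ge\alpha$. If $w^*$ is not a solution, then $C(w^*)$ is a witness of $\chi_i$, where $i$ is the first position at which it differs from $\alpha$. For {\sc SVL}, we have $\alpha\le t^*$ and $w^*=C^\alpha(w_0)$. If $\alpha<t^*$, then $C(w^*)$ is the unique witness of $\chi_i$, where $i$ is the position of the last zero of $\alpha$. In both cases $\alpha_i=0$, whereas property (2) forces $\alpha_i=1$. So $w^*$ is a solution.
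\end{proof}

The two theorems now follow from the next two lemmas.

\begin{lemma}\label{lem:lift1}
For the values of $\rho$ in Theorem~\ref{thm:pls}, there is a $\rho$-lift with $L=1$.
\end{lemma}

\begin{lemma}\label{lem:lift2}
Assume Hypothesis~\ref{hyp}. Let $d$ be large, $k=\lceil d/\ln d\rceil$, $B=\frac13(2k)^{-k}k^d$, and $\rho=B/2^{d+6}$. Then there is a weak $\rho$-lift for some constant $L$.
\end{lemma}

Since $(2k)^k=e^{d+o(d)}$, this value of $\rho$ is the one claimed in Theorem~\ref{thm:ug}.

\section{Conclusions and open problems}\label{sec:open}
Without Hypothesis~\ref{hyp}, our results place the best achievable factor between $2^{\Omega(d)}$ and $O(d/\log d)^d$. Can the matching lower bound be proved without the hypothesis, and from {\sf PLS} rather than {\sc SVL}? Can the reductions be made polynomial? A factor of $2e$ also remains in the base of the exponent, and for linear games the truth lies between $1+\epsilon_0$ and $2$. We have not optimized the constants for small $d\ge2$, where earlier bounds can be better than ours.

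\appendix
\section{Omitted proofs from Section~\ref{sec:tax}}
All inequalities are proved separately for each resource $e$ and each degree $k$. We write $D=k+1$ and drop the factor $a_{e,k}/D$. Let
\[\Delta(a|z)=(z+a)^D-z^D=\sum_{j=1}^D\binom Dj z^{D-j}a^j.\]
This is non-decreasing in $z$ and superadditive in $a$. Consider a set of players with weights $w$ summing to $x$, on a resource that carries other weight $z$. It contributes $\Delta(x|z)+k\sum w^D$ to its partial potential.

\subsection{Proof of Claim~\ref{cl:basic}}
On a resource of total weight $x$, a player of weight $w$ has true cost $Dwx^k$ and marginal cost $\Delta(w|x-w)+kw^D$. The two are equal for $k\le1$. In general, $\Delta(w|x-w)=w\sum_{i=0}^kx^{k-i}(x-w)^i$ lies between $wx^k$ and $Dwx^k-kw^2x^{k-1}$. Since $kw^D\le kw^2x^{k-1}$, the first statement follows.

Monotonicity in $A$ holds because $\Delta$ is monotone in $z$. Finally, add the players of $R$ one at a time. Each increases the potential by at least $\Phi^{\{u\}}(S)=t_u(s_u)/\lambda$.\qed

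\subsection{Proof of Lemma~\ref{lem:effect}}
On a resource used by $u$, let $w=w_u$, let $x$ be the weight of $R$, and let $z$ be the remaining weight. Distinguish whether $x\le\epsilon w/(2D)$ or not. In either case, $(w+x)^j\le(1+\epsilon)w^j+\xi x^j$ for $1\le j\le D$. Hence
\[\Delta(w|z+x)\le\sum_{j=1}^D\binom Djz^{D-j}(w+x)^j\le(1+\epsilon)\Delta(w|z)+\xi\Delta(x|z).\]
The term $kw^D$ does not depend on the other players, so the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:stretch}}
Let $X$ and $Y$ be the multisets of weights of the players of $R$ on the resource in $S$ and in $S'$. Denote their sums by $x$ and $y$, and their sums of $D$-th powers by $X_D$ and $Y_D$. Let $z$ be the weight from outside $R$, let $s=z+x$, and let $\Lambda=k+\lambda D$. The contributions to $\Phi_R(S)$, $\Phi_R(S')$, and $\sum_R\tilde c_u(S)$ are, respectively,
\[P=\Delta(x|z)+kX_D,\qquad P'=\Delta(y|z)+kY_D,\qquad M=\sum_{w\in X}\Delta(w|s-w)+\Lambda X_D .\]
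The contribution to $\sum_R\tilde c_u(S_{-u},s'_u)$ is at most $M'=\sum_{w\in Y}\Delta(w|s)+\Lambda Y_D$. It suffices to show that
\begin{equation}\label{eq:smooth}P+\mu qM'\le\beta P'+\mu M.\end{equation}

\head{The case $d=1$.} Take $\lambda=1/2$, $\mu=1$, and $\beta=2q^2$. For $k=0$, inequality \eqref{eq:smooth} reads $x+\frac32qy\le2q^2y+\frac32x$, which holds. For $k=1$ we have $M=P+x^2$, so \eqref{eq:smooth} reads
\[q(2yz+2xy+3Y_2)\le x^2+2q^2(2yz+y^2+Y_2).\]
This follows from $2qxy\le x^2+q^2y^2$ and $Y_2\le y^2$.

\head{The case $d\ge2$.} Let $I=\lceil d/\ln^2d\rceil$, $\sigma_D=DI/(D+I)$, and $K_D=1+D/\ln(1+\sigma_D/8)$. Then $K_D\ge2$. Also, $K_D$ is non-decreasing in $D$, because $\ln(1+\sigma_D/8)$ is concave in $D$ and vanishes at $0$. Take
\[\lambda=I^{d+1},\qquad\mu=2,\qquad\beta=\lceil4K_{d+1}^{d+1}\rceil+4(d+1)(1+\lambda).\]
Since $\ln(1+\sigma_{d+1}/8)=(1-o(1))\ln d$, this $\beta$ has the stated order.

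We have $P\le M$ and $M'\le\Delta(y|s)+\Lambda\Delta(y|z)$. As $\mu q\le4$, inequality \eqref{eq:smooth} follows once we prove
\begin{equation}\label{eq:core}4\Delta(y|s)\le M+4K_D^D\,\Delta(y|z).\end{equation}
We first bound $M$ from below. If $w\le s/I$, then $(1-w/s)^D\le1/(1+Dw/s)$ gives $\Delta(w|s-w)\ge\sigma_Dws^{D-1}$. If $w>s/I$, the tax gives $\Lambda w^D\ge Iws^{D-1}\ge\sigma_Dws^{D-1}$. Hence $M\ge\sigma_Dxs^{D-1}$.

If $x\le z$, then $\Delta(y|s)\le\Delta(y|2z)\le2^D\Delta(y|z)$, and \eqref{eq:core} holds. Otherwise $M\ge\sigma_Ds^D/2$, so \eqref{eq:core} holds if $\Delta(y|s)\le\sigma_Ds^D/8$. In the remaining case, $e^{Dy/s}\ge(1+y/s)^D>1+\sigma_D/8$. Thus $s+y\le K_Dy$, and $\Delta(y|s)\le K_D^Dy^D\le K_D^D\Delta(y|z)$.\qed

\section{Omitted proofs from Section~\ref{sec:algo}}
\subsection{Proof of Lemma~\ref{lem:key}}
Write $R=R_i$, $S=S^{i-1}$, $S'=S^i$, and $E=(1+\lambda)nb_i$. Consider a player of $R$ with $\hat c_u(S)\ge b_i$. Then $i>1$, and she was not frozen in phase $i-1$. So her marginal cost lies in $[b_i,b_{i-1})$, and she has no $q$-move for $\tilde c_u$ in $S$. Every other player of $R$ has $\tilde c_u(S)\le(1+\lambda)b_i$. Lemma~\ref{lem:stretch} therefore gives
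\begin{equation}\label{eq:up}\Phi_R(S)\le\beta\Phi_R(S')+\mu E.\end{equation}

Let $\ell_u$ be the marginal cost of $u$ just after her last move in the phase. Remove the players of $R$ from $S'$, and put them back in the order of their last moves. When $u$ is put back, everyone present uses the same strategy as just after her last move. By monotonicity she adds at most $\ell_u$ to the potential. So, as in \cite{CFGS}, $\Phi_R(S')\le\sum_R\ell_u$.

Consider a large move from $s$ to $s'$ that results in marginal cost $\ell$. It decreases $\tilde\Phi$ by at least
\[t_u(s)+\big[(p-1)\ell-t_u(s')\big].\]
Both summands are non-negative, since $t_u(s')\le\lambda\ell$. We keep the first summand for the first move of $u$ and the second summand for her last move. If her first move is small, then $t_u(s_u)\le\lambda b_i$. If her last move is small, then $\ell_u\le(1+\lambda)b_i$. In every case, her moves together decrease $\tilde\Phi$ by at least
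\[t_u(s_u)-t_u(s'_u)+(p-1)\ell_u-p(1+\lambda)b_i .\]
The total decrease equals $\Phi_R(S)-\Phi_R(S')+\sum_R(t_u(s_u)-t_u(s'_u))$. The taxes cancel, leaving $\Phi_R(S)-\Phi_R(S')\ge(p-1)\Phi_R(S')-pE$. Equivalently,
\begin{equation}\label{eq:down}\Phi_R(S')\le\Phi_R(S)/p+E.\end{equation}
Combining \eqref{eq:up} and \eqref{eq:down} gives $(1-1/q)\Phi_R(S)\le(\beta+\mu)E\le2\beta E$. Hence $\Phi_R(S)\le2pE/\gamma=Zb_i$. Then \eqref{eq:down} gives $\Phi_R(S')\le2E/\gamma+E\le Zb_i$.\qed

\section{Omitted proofs from Section~\ref{sec:hard}}
In this appendix, $o(1)$ refers to $N\to\infty$. We assume by padding that $N$ is large.

\subsection{Proof of Lemma~\ref{lem:wires}}
We may assume that all gates are NOR gates. Choose $\theta$ with $2\rho<\theta<(1+(L+1)^d)/\rho$, and give each gate a scale $\tau$. For each member of its wire, strategy $0$ is a private resource on which she has latency $\theta\tau$. Strategy $1$ consists of two new resources with latency $\tau(Lx)^d$, one for each input of the gate. We add each of them to the strategies that make the corresponding input equal to $1$.

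Strategy $1$ then has latency $2\tau$ if both inputs are $0$, and at least $(1+(L+1)^d)\tau$ otherwise. So a member who plays the wrong value has a $\rho$-move. This remains true if she bears additional latency of up to a small constant times $\tau$. Give the last gate a scale that is a large constant times $\sigma$. Going backwards in topological order, multiply the scale by a large constant times $s$ at each gate. The lemma follows by induction over the gates.\qed

\subsection{A proof system}
We use a standard algebraic PCP in the style of \cite{ALMSS}, with the linearization operator of \cite{S92}.

\head{Encoding.}
Turn $\chi$ into a 3CNF formula with $2^a=\mathrm{poly}(N)$ variables whose satisfying assignments correspond bijectively to the witnesses. Include a tautological clause $(x=0)\vee(x=1)\vee(x=1)$ for each variable $x$. Let $m=3a+3$ and $h=2m$, and let $\F$ be a field of characteristic two and size $\Theta(m^4)$.

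Write $z\in\F^m$ as $(z^1,z^2,z^3,b_1,b_2,b_3)$. Let $\hat\chi(z)$ be the multilinear extension of the indicator that $\bigvee_i(x_{z^i}=b_i)$ is a clause. Let $M_iG(z)=(1-z_i)G(z|_{z_i=0})+z_iG(z|_{z_i=1})$. For a map $f=(A,G_0,\dots,G_m):\F^m\to\Sigma=\F^{m+2}$, consider the following identities, for $1\le i\le m$:
\[A(z)=A(z^1,0),\quad A=M_iA,\quad G_0(z)=\hat\chi(z)\prod_{j=1}^3(A(z^j,0)-b_j),\quad G_i=M_iG_{i-1},\quad G_m=0 .\]
They say that $A$ is the multilinear extension of a satisfying assignment, and they determine the $G_i$ from $A$. So there is exactly one solution $f_w$ for each witness $w$, and it has degree at most $h$. At a given $z$, the identities involve the values of $f$ at $2m+4$ points.

\head{Views.}
A \emph{view} consists of a line $t\mapsto x+ty$, a point $z$, and a curve of degree at most $2m+5$ that passes through those $2m+4$ points at fixed parameters. Let $V$ be the set of all views. The \emph{entries} of a view are the parameters of its line and the remaining parameters of its curve. The line and the curve each get total probability $1/2$, and each entry is located at a point of $\F^m$.

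A \emph{label} of a view is a pair of polynomial maps $\F\to\Sigma$, of degrees at most $h$ for the line and $h(2m+5)$ for the curve. It is \emph{allowed} if its values at the fixed parameters satisfy the identities at $z$. Each $f$ of degree at most $h$ induces a label $f|_v$, and $f_w|_v$ is allowed. There are $2^{\mathrm{polylog}\,N}$ views and labels.

Two distinct labels of a view differ on at least $1/3$ of its entries. In a random view, the entries of the line are located at uniform and pairwise independent points, and so are those of the curve. Hence, for any function $\F^m\to[0,1]$, its average over a random view has variance $o(1)$.

\begin{claim}\label{cl:pcp}
Suppose that some of the views are given allowed labels, and that a table $\zeta:\F^m\to\Sigma$ agrees with the labels on all but a $\delta$ fraction of the entries. (Entries of unlabeled views count as disagreements.) If $\delta$ is below an absolute constant, then there is a witness $w$ such that $\zeta$ is $O(\delta)$-close to $f_w$ and all but an $O(\delta)$ fraction of the views have the label $f_w|_v$.
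\end{claim}
\begin{proof}
We use the low-degree test \cite{ALMSS,FS95}, which holds when $|\F|$ is at least a large constant times $h^3$. It states that if a function $\F^m\to\F$ has sufficiently small expected distance $\delta'$ from degree $h$ on a random line, then it is $2\delta'$-close to a polynomial of degree at most $h$.

Apply it to $\ell\circ\zeta$ for each $\F$-linear functional $\ell$ on $\Sigma$. The nearby polynomial is unique, so it depends linearly on $\ell$. It therefore equals $\ell\circ f$ for a single map $f$ of degree at most $h$. Averaging over $\ell$ shows that $\zeta$ is $O(\delta)$-close to $f$.

Since distinct labels are far apart, all but an $O(\delta)$ fraction of the views have the label $f|_v$, which is thus allowed. So the identities, which have degree at most $4h$, hold for most $z$. By the Schwartz--Zippel lemma they hold everywhere.
\end{proof}

Below, $\LL$ denotes the set of $\F_2$-linear functionals $\Sigma\to\F_2$.

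\subsection{Proof of Lemma~\ref{lem:lift1}}
Let $r$ be an integer that is at least a large absolute constant $r_0$. Suppose that
\[\rho\le r\qquad\text{and}\qquad(\rho-1)r^{19}\le2^d-1.\]
This covers $\rho=1+r_0^{-19}$ with $r=r_0$, and also $\rho=r=\lfloor2^{d/20}\rfloor$ for large $d$. In both cases $L=1$ is admissible.

\head{The gadget.}
There are layers $j=1,\dots,H$. Layer $j$ has a \emph{switch}, with strategies \emph{on} and \emph{off}. It also has one player per view, whose strategies are \emph{idle} and the labels of the view. We measure costs in layer $j$ in units of $2^j$ for view players and $2^j|V|$ for the switch. The output players are the view players of layer $H$.

A \emph{link} of strength $\sigma$ joins a set of strategies of one player to a set of strategies of another. It is a resource with coefficient $\sigma/(2^d-1)$, placed in all these strategies. A player using it pays the base cost $\sigma/(2^d-1)$, plus a \emph{penalty} $\sigma$ if the other player uses it too.

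The \emph{disagreement} of a label of $v$ with a layer is defined by the following experiment. Pick a random entry of $v$. Then pick a random view and entry, conditioned on being located at the same point. The disagreement is the probability that this view plays a label in that layer and that the two values differ.

A penalty of $\sigma$ times the disagreement can be built from links. Take each pair of entries at the same point, each $\ell\in\LL$, and each bit $b$. Link the labels whose value at the first entry has $\ell$-image $b$ to those whose value at the second has $\ell$-image $1-b$. The strength is $2\sigma/|\LL|$ times the probability of the pair given $v$. The experiment is symmetric, so both sides pay $\sigma$ times their disagreement. Within one layer we omit pairs from the same view; these have probability $o(1)$.

The penalties of layer $j$, in its units, are as follows.
\begin{itemize}
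\item The strategies \emph{idle} and \emph{off} each have a private penalty $r^2$.
\item The strategy \emph{idle} of each view is linked to \emph{on}, with strength $r^{11}$ view units.
\item A label pays $r^{18}$ times its disagreement with layer $j$.
\item Each label is linked, with strength $r^{13}$, to a control wire that carries $1$ if the label is not allowed.
\item If $j>1$, a label pays $r^4$ times its disagreement with layer $j-1$. The labels of each view are also linked, with strength $r^4$, to the strategy \emph{off} of switch $j-1$.
\item If $j=1$, each label is linked, with strength $r^4$, to an input wire that carries $1$ if the label differs from $f_w|_v$.
\end{itemize}
All layers share the same control wires, so property (1) of a lift holds. Each strategy meets links of total strength at most $r^{19}$ units. We add private resources so that every strategy has base cost exactly $r^{19}/(2^d-1)$. Outside resources add at most one unit. So in a $\rho$-approximate equilibrium, the penalties of the current strategy $s$ and of any alternative $s'$ satisfy
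\begin{equation}\label{eq:pen}\pen(s)\le r(\pen(s')+2).\end{equation}

\head{A layer whose switch is on holds a witness.}
The penalty for \emph{off} is at most $r^2+2r^4$. By \eqref{eq:pen}, at most an $r^{-5}$ fraction of the views are idle. Comparing with \emph{idle}, every label that is played has penalty below $r^{13}$. So it is allowed, and its disagreement with its own layer is at most $r^{-5}$.

Form a table by copying, at each point, the value of a random entry located there. Its expected error is $O(r^{-5})$. By Claim~\ref{cl:pcp}, there is a witness $w'$ such that all but an $O(r^{-5})$ fraction of the views play $f_{w'}|_v$.

\head{The top switch is on.}
Suppose not, and let $j$ be the least index such that switches $j,\dots,H$ are all off. In layer $j+1$, if it exists, \emph{idle} has penalty $r^2$ and every label has penalty at least $r^4$. So that layer is idle.

If $j>1$, let $f=f_{w'}$ for the witness held by layer $j-1$. For a point $x$, consider the probability that a random entry at $x$ belongs to a view of layer $j-1$ that does not play $f|_v$. Call $v$ \emph{good} if this probability, averaged over the entries of $v$, is at most $r^{-4}$. Its mean is $O(r^{-5})$, so by Chebyshev's inequality all but an $o(1)$ fraction of the views are good. If $j=1$, let $f=f_w$ and call every view good.

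Consider a good view $v$ in layer $j$. The label $f|_v$ receives a penalty of at most $1$ from below. Every other label receives at least $r^4/3-1$, whereas \emph{idle} has penalty $r^2$. By \eqref{eq:pen}, the view plays $f|_v$ or is idle.

Thus only an $o(1)$ fraction of layer $j$ plays wrong labels. By Markov's inequality, for all but an $o(1)$ fraction of the views, the label $f|_v$ has total penalty at most $2$. By \eqref{eq:pen}, those views are not idle. Then switch $j$ has penalty $o(1)$ for \emph{on} and at least $r^2$ for \emph{off}. This contradicts \eqref{eq:pen}.

So layer $H$ holds a witness $w'$. The circuit $\mathrm{Dec}$ takes the weighted plurality value at each point, which gives a table $O(r^{-5})$-close to $f_{w'}$. It then recovers $f_{w'}$, and hence $w'$, by the usual Reed--Muller decoding along lines.\qed

\subsection{Proof of Lemma~\ref{lem:lift2}}
The idea is to build, for each possible value of each bit of the proof, a group of players who collide heavily unless that value is correct. If it is correct, the unique game hides an order in which they can leave their collisions one after another. The collisions are modeled on the partition systems of \cite{F98,PG21}, and the cyclic shifts on the test of \cite{Sv13}.

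We choose the constants in the following order. Let $\Theta=9\rho(k+1)^d$. Choose $L\ge k$ with $(L/3)^d>\rho\Theta$, and let $T=(2L)^{d+1}$. Then choose a sufficiently small $\nu>0$, and finally a sufficiently small $\eta\le\nu$. Let $w$ be the unique witness and $f=f_w$.

\head{Flags and their unique games.}
A \emph{flag} is a triple $\phi=(x,\ell,b)\in\F^m\times\LL\times\F_2$. It is \emph{true} if $\ell(f(x))=b$. For each flag we form a constraint system. Its variables are the values of a table $\zeta$, a label for each view, and a polynomial map of degree at most $h$ for each line $t\mapsto x+ty$. There are two kinds of constraints, of equal total weight.
\begin{itemize}
\item The label of a random view is allowed and agrees with $\zeta$ at a random entry.
\item The polynomial of a random line through $x$ has $\ell$-image $b$ at $t=0$, and agrees with $\zeta$ at a random $t\ne0$.
\end{itemize}
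If $\phi$ is true, the restrictions of $f$ satisfy all constraints. Conversely, suppose that almost all constraints hold. Then $\zeta$ is close to $f$ by Claim~\ref{cl:pcp}. So some line polynomial with $\ell$-image $b$ at $0$ is the restriction of $f$, and $\phi$ is true.

Composition with an assignment tester \cite{D07} turns a system of binary constraints into a 3CNF formula, in time polynomial in the size of the system and of its alphabet. It loses only a constant factor in the fraction of violated constraints. In the satisfiable case, each new variable is an efficiently computable function of at most two old ones.

Now apply Hypothesis~\ref{hyp}. We obtain a unique game for each flag, all of the same size. If the flag is false, its value is at most $\eta$. If the flag is true, the intended labeling has value at least $1-\eta$. In either case, the intended label of a vertex $v$ is a known function of the values of $f$ at $\kappa=O(m^2)$ known points.

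Fix distinct $t_0,\dots,t_\kappa\in\F$, and let $\F^\circ=\F\setminus\{t_1,\dots,t_\kappa\}$. For $y\in\F^m$, let $\psi_{\phi,v,y}$ be the curve of degree at most $\kappa$ that passes through these points at $t_1,\dots,t_\kappa$ and through $y$ at $t_0$. For each $t\in\F^\circ$, the map $y\mapsto\psi_{\phi,v,y}(t)$ is a bijection.

A \emph{guess} is a polynomial map $g:\F\to\Sigma$ of degree at most $h\kappa$. Its values at $t_1,\dots,t_\kappa$ determine an \emph{answer} $a(g)\in[R]$, through the function above. The \emph{correct} guess is $f\circ\psi$, and its answer is the intended label $\Lambda(v)$. A guess \emph{names} the flags $(\psi(t),\ell,\ell(g(t)))$ for $(t,\ell)\in\F^\circ\times\LL$. The correct guess names only true flags. Since $h\kappa=o(|\F|)$, at least $1/3$ of the flags named by any other guess are false.

\head{Players and sites.}
There are stages $0,\dots,H$. In each stage $j\ge1$, each flag $\phi$ has $M=|W|T^R|\F|^m$ \emph{workers} $(\phi,v,\tau,y)$, where $v\in W$, $\tau\in\mathbb Z_T^R$, and $y\in\F^m$. We write $[\tau]$ for the set of the $T$ shifts of $\tau$ by constant vectors.

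A \emph{site} $\omega$ is an outcome of the following experiment. Pick $u\in U$, $\theta\in\mathbb Z_T^R$, and $J:[R]\to[k]$ uniformly. Then, independently for each $i\in[k]$:
\begin{itemize}
\item pick an edge $e_i=(u,v_i)$, recorded by its index at $u$, and a point $y_i\in\F^m$;
\item let $\bar\tau^i=\theta+\mathbf 1_{J=i}$, and obtain $\tau^i$ by resampling each coordinate of $\bar\tau^i$ with probability $\nu$.
\end{itemize}
The $i$-th \emph{member} of the site is the worker $(\phi,v_i,\tau^i\circ\pi_{e_i},y_i)$. With answer $a$, she \emph{takes} the site if $J(\pi_{e_i}(a))=i$. The $i$-th member is a uniformly random worker of $\phi$, and she and $e_i$ are independent of $J$. So, with any answer, a worker takes sites of total probability at most $1/M$.

\head{Resources and strategies.}
Each stage $j$ also has, for every pair $(x,\ell)$, a \emph{relay} of $L$ players with strategies $0$ and $1$. A \emph{slot} is a tuple $(\phi',v,\tau,t)$ with $t\in\F^\circ$. There are $2M|\LL||\F^\circ|$ slots. In stage $j$, each flag $\phi=(x,\ell,b)$ has the following resources.
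\begin{itemize}
\item For each site $\omega$ and each slot, a \emph{copy} of $\omega$ with coefficient $2^j\Pr[\omega]/(|\LL||\F^\circ|)$.
\item For each site $\omega$ and each member of relay $(x,\ell)$, a copy of $\omega$ with coefficient $2^j\Pr[\omega]M/L$.
\item For each tuple $(\phi',v,[\tau],t)$, a \emph{door} with coefficient $2^j/(|\LL||\F^\circ|)$.
\end{itemize}
The copies of $\omega$ have total coefficient $3M2^j\Pr[\omega]$. The doors of $\phi$ have total coefficient $2M2^j/T$.

A relay member playing $b$ uses her own copies of all sites of $(x,\ell,b)$ and all doors of $(x,\ell,1-b)$. The output players are the relay members of stage $H$.

We measure the costs of a worker $(\phi,v,\tau,y)$ of stage $j+1$ in units of $2^j$. She has a private \emph{fallback} strategy of cost $\Theta$, and one strategy for each guess $g$. The guess is \emph{early} if $\tau_{a(g)}=0$.
\begin{itemize}
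\item An early guess uses, for each flag that it names at parameter $t$, the stage-$j$ door $(\phi,v,[\tau],t)$ of that flag. These doors have total coefficient $1$.
\item Any other guess uses, for each flag that it names at parameter $t$, the stage-$j$ copies for slot $(\phi,v,\tau,t)$ of all sites of that flag. These have total coefficient $1$. It also uses all stage-$(j+1)$ copies of the sites of $\phi$ that the worker takes with answer $a(g)$. These have total coefficient at most $6$.
\end{itemize}
A slot and a point determine $y$. So each copy has at most one user besides the members of its site, and in stages $j\ge1$ its load is at most $k+1$.

The sites and resources do not depend on $\chi$, but the strategies do. We therefore give each worker all strategies that can arise from any curve, guess, answer, and list of incident edges (with their endpoints, indices, and permutations). The degree is constant, so there are $2^{\mathrm{polylog}\,N}$ of them. Each gets one more resource, with coefficient $1$. This resource is shared with a control wire, which uses it when the strategy is not among those described above for $\chi$. Such a strategy costs at least $(L+1)^d>\rho\Theta$ and is never played. The other strategies pay $1$ extra.

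In stage $0$ there are no workers. Instead, each flag has an input wire, which uses all copies of all its sites when the flag is false. All stages share the same control wires, so property (1) of a lift holds.

\head{The induction.}
Fix a $\rho$-approximate equilibrium. Let $x_\omega$ be the weight that the workers of a flag (or its input wire) put on site $\omega$. Call a stage \emph{sound} if $\E_\omega(x_\omega+1)^d$ is at most $2^d+1$ for all true flags and at least $B$ for all false flags. Stage $0$ is sound. We show that if stage $j$ is sound, then its relays play the true bits and, if $j<H$, stage $j+1$ is sound. The relays of stage $H$ then reveal $f$, and hence $w$, which proves the lemma.

\head{Relays.}
Apart from relay members, a door is available only to one class of $T$ workers, who share $\phi,v,[\tau],y$. Suppose that $n'$ of them play early guesses. For each $(t,\ell)$ they split between two doors, so one of them pays at least $(n'/2)^d$. This is at most $\rho\Theta$ because of the fallback, so $n'<L$. Hence a door has load at most $2L$.

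In units of $2^jM/L$, the true bit costs a relay member at most $(2^d+1)+(2L)^{d+1}/T+1=2^d+3$, including outside resources. The false bit costs at least $B>\rho(2^d+3)$. So all relay members play the true bit.

\head{Workers.}
A wrong early guess now costs at least $(L+1)^d/3>\rho\Theta$, so it is not played. Define the \emph{time} of a worker as $\tau_{\Lambda(v)}\in\{0,\dots,T-1\}$. Her correct guess is early exactly when her time is $0$, and each class has exactly one such worker. For her, the correct guess costs $2$. For any other worker it costs at most $6(k+1)^d+2^d+2<\Theta/\rho$. So nobody plays the fallback.

A wrong guess that is not early costs at least $B/3>\rho2^{d+4}$. Therefore:
\begin{equation}\label{eq:rule}\text{a worker whose correct guess costs at most $2^{d+4}$ plays it.}\end{equation}
In particular, the workers who play early guesses are exactly those of time $0$, which is a $1/T$ fraction.

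\head{True flags.}
Call a site \emph{clean} if $\Lambda$ satisfies its $k$ edges and coordinate $\Lambda(u)$ was not resampled in any $\tau^i$. A site fails to be clean with probability at most $k(\eta+\nu)$. In a clean site, only member $J(\Lambda(u))$ can take the site with her correct guess. Her time exceeds that of all other members by one, modulo $T$.

Let $\epsilon_t$ be the fraction of the workers of $\phi$ who have time $t$ and play a wrong guess. Then $\epsilon_0=0$. For $t\ge1$, call a site \emph{bad} if it is not clean or has a wrong member of time $t-1$. This has probability at most $k(\eta+\nu+\epsilon_{t-1})$.

Consider a worker of time $t$ and a site, not bad, that she takes with her correct guess. No other member takes it, so its copies have load at most $2$. Suppose that the bad sites of which she is a member have probability at most $(k+1)^{-d}/M$. Then her correct guess costs at most $6(2^d+1)+(2^d+1)+1\le2^{d+4}$. By \eqref{eq:rule} and Markov's inequality,
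\[\epsilon_t\le k^2(k+1)^d(\eta+\nu+\epsilon_{t-1}).\]
For small enough $\nu$, this gives $k(\eta+\nu+\sum_t\epsilon_t)\le(k+1)^{-d}$. A clean site whose members are all correct has $x_\omega\le1$. Hence $\E(x_\omega+1)^d\le2^d+1$.

\head{False flags.}
For $u\in U$ and $b\in[R]$, define $g_{u,b}(\tau)$ as follows. Pick a random edge $e=(u,v)$ and a random $y$. Then $g_{u,b}(\tau)$ is the probability that worker $(\phi,v,\tau\circ\pi_e,y)$ plays a non-early guess whose answer $a$ has $\pi_e(a)=b$.

Label each $v$ by the answer of a random one of its workers, and each $u$ by its best $b$. The unique game has value at most $\eta$, so $\E_u\max_b\E g_{u,b}\le\eta$.

Let $h_{u,b}$ be the average of $g_{u,b}$ under resampling each coordinate with probability $\nu$. By hypercontractivity \cite[Chapter 10]{OD14}, there is $s\in(1,2)$, depending only on $T$ and $\nu$, such that $\|h_{u,b}\|_2\le\|g_{u,b}\|_s$. Put $c=2/s-1\in(0,1)$. Using $g_{u,b}\ge0$, $\sum_bg_{u,b}\le1$, and Jensen's inequality, we get
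\[\E_u\sum_b\|h_{u,b}\|_2^2\le\E_u\sum_b(\E g_{u,b})^{1+c}\le\eta^c .\]

Given $(u,\theta,J)$, the events that the $i$-th member takes the site with a non-early guess are independent. Their probabilities are
\[P_i=\sum_bh_{u,b}(\bar\tau^i)\,\mathbf 1[J(b)=i].\]
The vector $\bar\tau^i$ is uniform and independent of $J$. So, given $(u,\bar\tau^i)$, the variable $P_i$ has mean $\frac1k\sum_bh_{u,b}(\bar\tau^i)$ and variance at most $\sum_bh_{u,b}(\bar\tau^i)^2$.

The quantity $1-\sum_bh_{u,b}(\bar\tau^i)$ is non-negative and has expectation $1/T$. By Markov's and Chebyshev's inequalities, $P_i\ge\frac1{2k}$ except with probability $4/T+16k^2\eta^c$. For small enough $\eta$, all $k$ of these bounds hold together with probability at least $1/2$. The members of a site are distinct except with probability $k^2/|\F|^m=o(1)$. Hence $\Pr[x_\omega=k]\ge\frac13(2k)^{-k}$, and so $\E(x_\omega+1)^d\ge B$. Thus stage $j+1$ is sound.\qed

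\end{document}
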